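\documentclass{article}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\du}[1]{{}^{\vee}#1}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ts}{\tilde{s}}
\DeclareMathOperator{\Tr}{Trans}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\wh}{wh}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{L-packets over strong real forms of disconnected groups}
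\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Arancibia Robert and Mezo showed that the parameterization of tempered L-packets by Adams, Barbasch and Vogan is the endoscopic one of Kaletha, Langlands and Shelstad. We extend this to all L-parameters and to the strong real forms of a disconnected group $G\rtimes A$. The standard modules of Adams, Barbasch and Vogan have canonical extensions which satisfy the normalized twisted character identities and are compatible with Whittaker models. This proves Kaletha's refined local Langlands conjecture for disconnected groups over $\R$, which was known for tori and for discrete parameters.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group, quasisplit over $\R$. Fix a Whittaker datum and a finite subgroup $J\subset Z(G)$ defined over $\R$, and write $\du{G}^{\hat J}$ for the dual group of $G/J$. For an L-homomorphism
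$$\phi:W_\R\to{}^LG$$
let $\bS_\phi$ be the preimage in $\du{G}^{\hat J}$ of the centralizer of $\phi$. Its component group $\cS_\phi$ is finite and abelian.

Adams, Barbasch and Vogan attach to each character $\tau$ of $\cS_\phi$ a strong real form $\delta(\tau)$ of type $J$ and an irreducible representation $\pi_\tau^{\mathrm{ABV}}$ of $G(\R,\delta(\tau))$ (\cite[Theorem 10.11]{abv}). We write $I(\phi,\tau)$ for the standard module whose Langlands quotient is $\pi_\tau^{\mathrm{ABV}}$. For tempered $\phi$, Kaletha builds on the work of Langlands and Shelstad to attach to $\tau$ a representation $\pi_\tau^{\mathrm{KLS}}$ of a rigid inner twist (\cite[Section 5.6]{kal}). The main theorem of Arancibia Robert and Mezo \cite{am} is that
\begin{equation}\label{ameq}
\pi_\tau^{\mathrm{ABV}}=\pi_\tau^{\mathrm{KLS}}\qquad\text{for tempered }\phi.
\end{equation}
The right-hand side is characterized by the endoscopic character identities. Thus (\ref{ameq}) says that the tempered representations of \cite{abv} satisfy these identities. We shall prove this statement for every $\phi$, and in twisted endoscopy as well.

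The setting is that of Kaletha's conjecture for disconnected groups \cite{kald}. Let $A$ be a finite group, not necessarily abelian. We assume that it acts on $G$ preserving the real pinning which defines the Whittaker datum, and that it fixes $J$ pointwise. A strong real form $\delta$ of type $J$ determines a group of real points $\tilde G(\R,\delta)$ of $\tilde G=G\rtimes A$. Let $\tilde\bS_\phi\subset\du{G}^{\hat J}\rtimes A$ be the preimage of the centralizer of $\phi$ in $\du{G}\rtimes A$, and let $\tilde\cS_\phi$ be its component group. Form the fibre product
$$\cG_\phi(\delta)=\tilde G(\R,\delta)\times_A\tilde\cS_\phi .$$
Its subgroup $G(\R,\delta)\times\cS_\phi$ acts on
$$V_\phi(\delta)=\bigoplus_{\tau\in X_\phi(\delta)}I(\phi,\tau)\boxtimes\tau^{-1},\qquad X_\phi(\delta)=\{\tau:\delta(\tau)\text{ is equivalent to }\delta\}.$$
A semisimple element $\ts\in\tilde\bS_\phi$ over $\theta^{-1}\in A$ determines a twisted endoscopic group and a parameter for it. We denote by $\Tr(\phi,\ts)$ the transfer of the corresponding stable standard character, formed with Kaletha's normalized transfer factor (Section \ref{transfer}). It is a function on the strongly regular elements of $\tilde G(\R,\delta)$ over $\theta$. Let $e(\delta)$ be the Kottwitz sign, and let $\delta_q$ be the quasisplit strong real form. Our main result is the following.

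\begin{thm}\label{main}
Let $\phi$ be any L-homomorphism and $\delta$ any strong real form of type $J$.
\begin{enumerate}[label=(\alph*)]
\item The action on $V_\phi(\delta)$ extends to an action of $\cG_\phi(\delta)$ whose character $\Theta$ satisfies
\begin{equation}\label{identity}
e(\delta)\,\Theta(x,\ts^{-1})=\Tr(\phi,\ts)(x)
\end{equation}
for all semisimple $\ts\in\tilde\bS_\phi$ and all strongly regular $x$ with $(x,\ts^{-1})\in\cG_\phi(\delta)$. The extension is unique up to isomorphism.
\item If $\delta=\delta_q$, then the elements $(\theta,v)\in\cG_\phi(\delta_q)$ with $\theta\in A$ fix the Whittaker functional on $I(\phi,1)$.
\end{enumerate}
\end{thm}

For trivial $A$ and tempered $\phi$, part (a) is equivalent to (\ref{ameq}), and we use this case in the proof. We record two consequences. The first was anticipated in \cite{am}. In it, $\pi_\tau^{\mathrm{KLS}}$ is defined for nontempered $\phi$ through the Langlands classification.

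\begin{cor}\label{cor1}
The equality $\pi_\tau^{\mathrm{ABV}}=\pi_\tau^{\mathrm{KLS}}$ holds for all $\phi$ and $\tau$.
\end{cor}

For the second, let $A_\delta$ be the image of $\tilde G(\R,\delta)$ in $A$, and let $\tilde\cS_{\phi,\delta}$ be the preimage of $A_\delta$ in $\tilde\cS_\phi$. Let $\Pi_\phi(\tilde G,\delta)$ be the set of irreducible admissible representations of $\tilde G(\R,\delta)$ whose restriction to $G(\R,\delta)$ contains some $\pi^{\mathrm{ABV}}_\tau$ with $\tau\in X_\phi(\delta)$.

\begin{cor}\label{cor2}
There is a canonical bijection $\tilde\tau\mapsto\tilde\pi_{\tilde\tau}$ from the irreducible representations of $\tilde\cS_{\phi,\delta}$ lying over $X_\phi(\delta)$ to $\Pi_\phi(\tilde G,\delta)$. If $\phi$ is tempered, then
\begin{equation}\label{kalid}
e(\delta)\sum_{\tilde\tau}\tr\tilde\tau(\ts)\,\Theta_{\tilde\pi_{\tilde\tau}}(x)=\sum_{c\in\tilde G(\R,\delta)/G(\R,\delta)}\Tr(\phi,\ts)(c^{-1}xc)
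\end{equation}
for all semisimple $\ts\in\tilde\bS_\phi$ over $A_\delta$. Here $\Tr(\phi,\ts)$ is extended by zero outside its coset. If $\delta=\delta_q$ and $\phi$ is tempered, then the trivial representation corresponds to the representation induced from the Whittaker-normalized extension of $\pi_1^{\mathrm{ABV}}$ to its stabilizer.
\end{cor}

This is the real case of the refined local Langlands conjecture of \cite{kald} (Conjecture 7.2.1 there, see also \cite[Section 1.2]{km}). Kaletha proved it when $G$ is a torus. Kaletha and Mezo \cite{km} proved it for discrete $\phi$, with the Whittaker normalization supplied by an appendix of Davis. Earlier, Mezo \cite{mezo1,mezo2} and Waldspurger \cite{wal} established tempered spectral transfer for one coset at a time. Their coefficients are not identified with a representation of $\tilde\cS_\phi$. For twisted general linear groups, the normalized identities are part of \cite{arthur,mok}.

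The tempered case does not follow from the discrete case by parabolic induction. Indeed, $\tilde\bS_\phi$ may normalize no parabolic subgroup whose Levi factor is minimal for $\phi$. This happens already for base change for $\mathrm{GL}_2$. We therefore begin with the fundamental series, for which we compute both sides of (\ref{identity}) directly. The results of \cite{km} are not used.

Several ideas in the proof come from earlier work. The passage from regular to general parameters by translation and induction goes back to Shelstad \cite{she82}, and was used in twisted endoscopy by Mezo \cite{mezo1,mezo2}. Our comparison of the transfer factor with the Weyl denominator is modelled on that of Adams and Kaletha \cite{ak} for connected groups. Building the packets from Kaletha's pairing for tori, corrected by a sign character of $A$, is the method of \cite{km}. Part (b) is proved by a different method from that of Davis, namely by coherent continuation on the endoscopic group.

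For nontempered $\phi$, identity (\ref{identity}) concerns standard modules. We do not prove twisted identities for nontempered Arthur packets, for which one would want a twisted form of \cite[Theorem 1.24]{abv}.

The paper is arranged as follows. Section \ref{forms} treats strong real forms of $\tilde G$, their fundamental series, and a pairing for tori. Section \ref{transfer} recalls the transfer and proves its descent to Levi subgroups. Section \ref{abvsec} deals with trivial $A$, and Section \ref{fundsec} with fundamental parameters. The proofs are completed in Section \ref{compsec}.

\section{Strong real forms of disconnected groups}\label{forms}

Fix an $A$-stable real pinning $(B,T,\{X_\alpha\})$ of $G$. The Whittaker datum is the one defined by this pinning and the character $t\mapsto e^{2\pi it}$ of $\R$. Every Whittaker datum with an $A$-stable representative arises from such a pinning. For $\theta\in A$ we write $G^\theta$ for the identity component of the fixed-point group.

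The element $\delta_q$ has order two, acts on $G$ by complex conjugation, and commutes with $A$. A \emph{strong real form of type $J$} is an element $\delta\in G\delta_q$ with $\delta^2\in J$, and equivalence is $G$-conjugacy. The groups $G(\R,\delta)$ and $\tilde G(\R,\delta)$ are the centralizers of $\delta$ in $G$ and $\tilde G$. We identify $\delta$ with a rigid cocycle $z$ as in \cite[Theorem 5.2]{kal} and \cite[Section 2]{am}.

We use the Weil form ${}^LG=\du{G}\rtimes W_\R$, where $W_\R=\C^\times\cup j\C^\times$. The group $A$ acts on $\du{G}$ on the left and preserves a pinning with Borel pair $(\du{B},\du{T})$. We write
$$\phi(\zeta)=\zeta^\lambda\bar\zeta^\mu\times\zeta,\quad \zeta\in\C^\times,\qquad \mu=\mathrm{Ad}(\phi(j))\lambda .$$
Thus $\lambda$ is the infinitesimal character, and $\phi$ is tempered exactly when $\re(\lambda+\mu)=0$. We call $\phi$ \emph{regular} if $\lambda$ is regular. We call it \emph{fundamental} if in addition $\lambda+\mu$ is central.

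A standard real Levi subgroup $M$, with parabolic subgroup $P\supset B$, inherits all this structure when $A$ is replaced by the stabilizer $A_M$ of $M$. For a subset $E\subset\tilde\bS_\phi$, we say that $M$ \emph{contains} $(\phi,E)$ if $\phi(W_\R)\subset{}^LM$ and $E\subset\du{M}^{\hat J}\rtimes A_M$.

Such Levi subgroups will be produced as follows. Let $\kappa$ be a real cocharacter of $\du{G}$ which is centralized by $\phi$ and $E$. After conjugation it is a dominant element of $X_*(\du{T})\otimes\R$. Its centralizer is then the dual of a standard Levi subgroup which contains $(\phi,E)$.

\begin{lem}\label{levi}
Two strong real forms in $M\delta_q$ which are $G$-conjugate are $M$-conjugate. Consequently, if $\delta\in M\delta_q$ and $\theta\in A_M\cap A_\delta$, then $M\theta$ meets $\tilde G(\R,\delta)$.
\end{lem}
\begin{proof}
Suppose that $\delta$ and $g\delta g^{-1}$ lie in $M\delta_q$. The pairs $(P,M)$ and $g^{-1}(P,M)g$ are both $\delta$-stable, so they are conjugate under $G(\R,\delta)$. After multiplying $g$ on the right by an element of this group, we may assume that $g$ normalizes $(P,M)$. Then $g\in M$. For the second assertion, apply the first to $\delta$ and $\theta\delta\theta^{-1}$.
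\end{proof}

\subsection{Representations}

Representations are admissible of finite length, and are taken up to infinitesimal equivalence. Their characters are locally integrable functions, analytic on the regular set (\cite{bou}). By a \emph{twisted character over $\theta$} we mean a linear combination of characters of extensions of irreducible representations of $G(\R,\delta)$, restricted to the coset of $\tilde G(\R,\delta)$ over $\theta$. The twisted characters of inequivalent $\theta$-stable irreducible representations are nonzero and linearly independent.

A semisimple element $x\in\tilde G$ is \emph{strongly regular} if its centralizer in $G$ is abelian. The centralizer of that group is then a maximal torus $S_x$, and it lies in every Borel subgroup normalized by $x$. Put $D(x)=\det(1-x\,|\,\mathfrak g/\fs_x)$. If $\delta\in M\delta_q$ and $\theta\in A_M$, then normalized parabolic induction acts on twisted characters by
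\begin{equation}\label{indchar}
|D(x)|^{1/2}\,\Ind_P^G(\Theta)(x)=\sum_m|D^M(m)|^{1/2}\,\Theta(m)
\end{equation}
(\cite[Lemme 7.1.3]{bou}). The sum is over the $M(\R,\delta)$-classes of elements $m\in M\theta$ which are $G(\R,\delta)$-conjugate to $x$. We use (\ref{indchar}) to define $\Ind_P^G$ on all invariant functions.

Let $\fB(\delta)$ be the set of Borel subgroups $C$ which are opposite to $\delta C\delta^{-1}$. Each $C\in\fB(\delta)$ contains a unique $\delta$-stable maximal torus $S_C$, which is fundamental. Write $\fn_C$ for the nilradical of the Lie algebra of $C$, and $\rho_C$ for the half-sum of its roots.

Fix a Cartan decomposition $\mathfrak g=\fk\oplus\fp$ which is compatible with a maximal compact subgroup $\tilde K$ of $\tilde G(\R,\delta)$. Every $G(\R,\delta)$-orbit on $\fB(\delta)$ contains subgroups $C$ stable under the Cartan involution. For these, the number $q(\delta)=\dim\fn_C\cap\fp$ does not depend on $C$. We put $q(G)=q(\delta_q)$, so that $e(\delta)=(-1)^{q(\delta)-q(G)}$.

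Let $\cG=\tilde G(\R,\delta)\times_A\Sigma$, where $\Sigma$ is a finite group mapping to $A$, and let $\mathcal K=\tilde K\times_A\Sigma$. Take $C$ stable under the Cartan involution. Let $\Lambda$ be a character of the stabilizer of $C$ in $\cG$ such that $d\Lambda+\rho_C$ is strictly dominant. We denote by $\mathcal R(C,\Lambda)$ the representation of $\cG$ obtained by cohomological induction in degree $\dim\fn_C\cap\fk$. It has infinitesimal character $d\Lambda+\rho_C$, and the other degrees vanish (\cite[Chapter V]{kv}). The highest weight line of its lowest $\mathcal K$-type is $\Lambda\otimes\bigwedge^{\mathrm{top}}(\fn_C\cap\fp)$.

The next formula is due in substance to Bouaziz \cite{bou}. We include a derivation because its sign matters.

\begin{lem}\label{charform}
Let $\mathcal T$ be the stabilizer of $C$ in $\mathcal K$. The character of $\mathcal R(C,\Lambda)$ at a strongly regular element $y\in\mathcal K$ is
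$$(-1)^{q(\delta)}\sum_{\substack{k\in\mathcal K/\mathcal T\\ k^{-1}yk\in\mathcal T}}\frac{\Lambda(k^{-1}yk)}{\det(1-k^{-1}y^{-1}k\,|\,\fn_C)} .$$
\end{lem}
\begin{proof}
Write $\fn=\fn_C$. By the Blattner formula (\cite[Theorem 5.64]{kv}), a $\mathcal K$-type $U$ has multiplicity
$$(-1)^{\dim\fn\cap\fk}\sum_{m\ge0}\int_{\mathcal T}\overline{\tr U(t)}\,\det(1-t^{-1}|\,\fn\cap\fk)\,\Lambda(t)\det(t\,|\,\fn)\,\tr\big(t\,|\,\mathrm{Sym}^m(\fn\cap\fp)\big)\,dt .$$
Insert a factor $r^m$ with $0<r<1$. By Weyl's integration formula, the result is the Fourier coefficient at $U$ of the function $y\mapsto\sum_kF_r(k^{-1}yk)$, where
$$F_r(t)=\frac{(-1)^{\dim\fn\cap\fk}\,\Lambda(t)\det(t\,|\,\fn)}{\det(1-t\,|\,\fn\cap\fk)\,\det(1-rt\,|\,\fn\cap\fp)} .$$
Letting $r\to1$ shows that the $\mathcal K$-character is given by the asserted formula on the regular set.

It remains to see that the $\mathcal K$-character agrees there with the global character $\Theta$. Let $f$ be a smooth function on $\mathcal K$ supported in the regular set, and write $\pi=\mathcal R(C,\Lambda)$. The operator $\pi(f)$ is of trace class. Near $g=1$, the continuous functions $\tr(\pi(g)\pi(f))$ and $\int_{\mathcal K}\Theta(gk)f(k)\,dk$ represent the same distribution. Hence they agree at $g=1$.
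\end{proof}

A Borel subgroup in $\fB(\delta)$ which is normalized by a strongly regular element of $\tilde K$ is stable under the Cartan involution. The sum in Lemma \ref{charform} therefore runs over all $\cG$-conjugates of $C$ normalized by $y$.

Let $\lambda$ be the infinitesimal character of a fundamental parameter. Since $\lambda-\mu$ is a cocharacter, $\lambda$ is real on the coroots. Let $\lambda_C$ be its $C$-dominant representative on $\fs_C$. This linear form vanishes on $\fs_C\cap\fp\cap[\mathfrak g,\mathfrak g]$.

An essentially tempered irreducible representation of $G(\R,\delta)$ with infinitesimal character $\lambda$ has continuous parameter zero on the derived group. These representations are thus the \emph{fundamental series} $\mathcal R(C,\chi)$, where $C\in\fB(\delta)$ and $\chi$ is a character of $S_C(\R)$ with differential $\lambda_C-\rho_C$. The pair $(C,\chi)$ is unique up to conjugacy (\cite[Chapter XI]{kv}).

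\begin{lem}\label{unique}
A twisted character formed from fundamental series with infinitesimal character $\lambda$ is zero if it vanishes on the strongly regular elements of $\tilde K$.
\end{lem}
\begin{proof}
Suppose that $\mathcal R(C,\chi)$ occurs. Then some $x_0\in\tilde K$ over $\theta$ fixes $(C,\chi)$. Let $T_c=S_C(\R)\cap\tilde K$, and let $T_0$ be the identity component of the centralizer of $x_0$ in $T_c$. The complexified Lie algebra of $T_0$ contains the half-sum of the $C$-positive coroots. Hence the strongly regular elements are dense in $x_0T_c$.

Multiply the twisted character by $\det(1-x^{-1}|\,\fn_C)$ and restrict it to $x_0T_c$. By Lemma \ref{charform} we obtain a sum of terms indexed by $x_0$-stable pairs $(C',\chi')$ with $S_{C'}=S_C$. Under translation by $T_0$, such a term transforms by a character with differential $\lambda_{C'}-\rho_C$.

If $C'\ne C$, then $\lambda_{C'}-\lambda_C$ is nonzero, is fixed by $x_0$, and vanishes on $\fs_C\cap\fp$. It is therefore nonzero on the Lie algebra of $T_0$. So the terms with $C'=C$ have sum zero by themselves. They are multiples of the functions $x_0t\mapsto\chi'(t)$ for distinct characters $\chi'$ of $T_c$. Hence the coefficient of $\mathcal R(C,\chi)$ is zero.
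\end{proof}

\subsection{A fundamental torus}

Write the sum of the positive coroots as $\sum r_\alpha\alpha^\vee$, with $\alpha$ simple. Let $\iota:\mathrm{SL}_2\to G_{\mathrm{sc}}$ be the principal homomorphism with nilpotent elements $\sum\sqrt{r_\alpha}X_{\alpha}$ and $f=\sum\sqrt{r_\alpha}X_{-\alpha}$. It is defined over $\R$, and its image is fixed by $A$. Let $n(w_0)$ be the Tits representative of the long Weyl group element.

\begin{lem}\label{tits}
We have $\iota\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)=n(w_0)$.
\end{lem}
\begin{proof}
Call the left-hand side $n'$. Both $n'$ and $n(w_0)$ send $X_\alpha$ to $-X_{w_0\alpha}$ for every simple $\alpha$, so they differ by a central element.

Let $v$ be a highest weight vector in a fundamental representation. The lowest weight component of $\exp(f)v$ is $(n')^{-1}v$. By Trotter's formula, $\exp(f)$ is a limit of products of elements $\exp(tX_{-\alpha})$ with $t\ge0$. Generalized minors are nonnegative on such products (\cite[Theorem 3.1]{fz}). This means that $(n')^{-1}v$ is a nonnegative multiple of $n(w_0)^{-1}v$. The central element thus acts by a nonnegative root of unity in every fundamental representation, and so is trivial.
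\end{proof}

Set
$$h=\iota\left(\tfrac{1}{\sqrt2}\left(\begin{smallmatrix}1&i\\i&1\end{smallmatrix}\right)\right),\qquad S_0=hTh^{-1},\qquad B_0=hBh^{-1}.$$
The pair $(B_0,S_0)$ is $A$-stable, and $B_0\in\fB(\delta_q)$. Write $\fn_0=\fn_{B_0}$. The Cartan involution of $G(\R,\delta_q)$ defined by the pinning commutes with $A$ and preserves $B_0$.

\begin{lem}\label{sign}
The character $\eta(\theta)=\det(\theta\,|\,\fn_0\cap\fp)$ of $A$ satisfies $\eta(\theta)=(-1)^{q(G)-q(G^\theta)}$.
\end{lem}
\begin{proof}
Conjugation by $\iota(\mathrm{diag}(i,-i))$ commutes with $A$ and with the Cartan involution, and carries $\fn_0$ to the opposite nilradical. Hence $\fn_0\cap\fp$ is a self-dual representation of $A$. It follows that $\eta(\theta)$ is $-1$ raised to the codimension of the $\theta$-fixed subspace. That subspace has dimension $q(G^\theta)$.
\end{proof}

\subsection{Pairings for real algebraic tori}

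Let $f:S\to U$ be a homomorphism of real tori with $J\subset\ker f$. A \emph{hypercocycle} is a pair $(z,u)$, where $z$ is a rigid cocycle in $S$ and $u\in U$ has coboundary $f(z)$. A \emph{dual hypercocycle} is a pair $(b,s)$, where $b\in Z^1(W_\R,\du{U})$ and the image of $s\in\du{S}^{\hat J}$ in $\du{S}$ has coboundary $f^*(b)$.

There is a bimultiplicative pairing $\langle(z,u),(b,s)\rangle_f$, defined in \cite[Appendix A.3]{ks} and extended to rigid cocycles in \cite{kald}. It depends only on hypercohomology classes and is functorial in the complex. It reduces to the Langlands pairing when $S$ is trivial (see \cite[Section 4.3]{ks12} for the sign). When $U$ is trivial it reduces to the Tate--Nakayama pairing, which is trivial on identity components.

Suppose that $A$ acts on $S$ and fixes $J$ pointwise. Let $\delta\in S\delta_q$ have cocycle $z$, and let $\phi_S$ be a parameter for $S$. If $x=t\theta$ centralizes $\delta$ and $\ts=s\theta^{-1}$ centralizes $\phi_S$, we put
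\begin{equation}\label{pairing}
\langle x,\ts\rangle=\big\langle(z^{-1},t),(\phi_S^{-1},s)\big\rangle_{1-\theta}.
\end{equation}
This number is unchanged when $(\delta,x)$ is conjugated by $S$, when $(\phi_S,\ts)$ is conjugated by $\du{S}^{\hat J}$, and when all the data are moved by an element of $A$. The following lemma is the heart of Kaletha's theorem for disconnected tori \cite{kald}. We give a formal proof.

\begin{lem}\label{mult}
We have $\langle x_1x_2,\ts_2\ts_1\rangle=\langle x_1,\ts_1\rangle\langle x_2,\ts_2\rangle$.
\end{lem}
\begin{proof}
We use additive notation, and put $z'=-z$ and $b=-\phi_S$. Functoriality for the sum map and the two projections $S\times S\to S$ shows that
$$\langle(z',u_1+u_2),(b,v_1+v_2)\rangle_{f_1+f_2}=\langle(z',u_1),(b,v_1)\rangle_{f_1}\,\langle(z',u_2),(b,v_2)\rangle_{f_2}$$
whenever the right-hand side is defined. Apply this with
$$f_1=1-\theta_1,\quad u_1=t_1,\quad v_1=s_1,$$
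$$f_2=\theta_1(1-\theta_2),\quad u_2=\theta_1t_2,\quad v_2=s_2-(1-\theta_2^{-1})s_1 .$$
The left-hand side is $\langle x_1x_2,\ts_2\ts_1\rangle$, and the first factor is $\langle x_1,\ts_1\rangle$. By functoriality, the second factor is $\langle(z',t_2),(\theta_1^{-1}b,v_2)\rangle_{1-\theta_2}$. Since $\theta_1^{-1}b=b-\partial s_1$, the pair $(\theta_1^{-1}b,v_2)$ differs from $(b,s_2)$ by the hypercoboundary of $s_1$. So the second factor is $\langle x_2,\ts_2\rangle$.
\end{proof}

\section{The normalized twisted transfer}\label{transfer}

Let $\ts\in\tilde\bS_\phi$ be semisimple and lie over $\theta^{-1}$. After conjugation, $\ts=s\theta^{-1}$ with $s\in\du{T}^{\hat J}$. Let $\du{H}$ be the connected centralizer of $\ts$ in $\du{G}$, and put $\mathcal H=\du{H}\,\phi(W_\R)$. These data define a quasisplit twisted endoscopic group $H$.

Choose a $z$-extension $H_1\to H$ and an L-embedding $\xi_1:\mathcal H\to{}^LH_1$ (\cite[Section 2.2]{ks}). Put $\phi_H=\xi_1\circ\phi$. Let $\lambda_H$ be its infinitesimal character, and let $S\Theta_{\phi_H}$ be the sum of the standard characters of $H_1(\R)$ attached to it. We only consider virtual characters of $H_1(\R)$ on which the kernel of $H_1(\R)\to H(\R)$ acts as it does on $S\Theta_{\phi_H}$. For a stable such $\Theta$, put
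\begin{equation}\label{transdef}
\Tr(\Theta)(x)=|D(x)|^{-1/2}\sum_\gamma\Delta(\gamma_1,x)\,|D^H(\gamma)|^{1/2}\,\Theta(\gamma_1).
\end{equation}
The sum is over the stable classes of norms $\gamma\in H(\R)$ of $x$, and $\gamma_1\in H_1(\R)$ is a lift of $\gamma$. By the twisted Weyl integration formula, (\ref{transdef}) is the map dual to Shelstad's transfer of test functions \cite{she12}. We set $\Tr(\phi,\ts)=\Tr(S\Theta_{\phi_H})$.

We recall the factor $\Delta$ from \cite{ks,ks12,kald}. Let $T_H$ be the centralizer of $\gamma$, and $T_{H_1}$ its preimage in $H_1$. Choose an admissible real isomorphism $T_H\cong S/(1-\theta)S$, where $S$ is a $\theta$-stable real maximal torus of $G$ lying in a $\theta$-stable Borel subgroup. Then $\gamma$ is a norm of $x$ when $(\delta,x)$ is $G$-conjugate to a pair $(\delta',t\theta)\in S\delta_q\times S\theta$ such that $t$ maps to $\gamma$. Choose $a$-data and $\chi$-data for the restricted roots of $S$. The term $\Delta_{IV}$ is already built into (\ref{transdef}), and the remaining terms are
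$$\Delta=\varepsilon\cdot\Delta_I^{-1}\,\Delta_{II}\,\Delta_{III}^{-1}.$$
\begin{itemize}
\item The local constant is $\varepsilon=i^{\,d(T^\theta)-d(T_H^{\min})}$. Here $T_H^{\min}$ is a minimal Levi subgroup of $H$, and $d$ denotes the dimension of the maximal anisotropic subtorus.

\item The term $\Delta_I$ pairs $s$ with the twisted splitting invariant of $S$ (\cite[Sections 2.2 and 3.4]{ks12}).

\item The term $\Delta_{II}$ is a quotient (\cite[Section 4.3]{ks}). Write $N\alpha$ for the sum of the $\theta$-orbit of a root $\alpha$. The numerator has one factor for each Galois orbit of restricted roots. It is $\chi_\alpha((N\alpha(t)-1)/a_\alpha)$ for indivisible restricted roots (types $R_1$ and $R_2$), and $\chi_\alpha(N\alpha(t)+1)$ for divisible ones (type $R_3$). The denominator is the product of $\chi_\beta((\beta(\gamma)-1)/a_\beta)$ over the Galois orbits of roots $\beta$ of $H$.

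\item The term $\Delta_{III}$ is a pairing for the complex $1-\theta:S\to S\times_{T_H}T_{H_1}$. The $\chi$-data give L-embeddings $\xi_S:{}^LS\to{}^LG$ and $\xi_H:{}^LT_{H_1}\to{}^LH_1$ by the construction of \cite[Section 2.6]{ls}. For $\xi_S$ this construction is carried out in $(\du{G})^\theta$. Given $w\in W_\R$, choose $u\in\mathcal H$ over $w$ which acts on $\du{T}_H$ as $w$ does. Write $u=\xi_S(b(w)\times w)$ and $\xi_1(u)=\xi_H(b_1(w)\times w)$. If $z$ is the cocycle of $\delta'$, then
$$\Delta_{III}=\big\langle(z^{-1},(t,\gamma_1)),\,((b^{-1},b_1),s)\big\rangle .$$
\end{itemize}
The product does not depend on the choices made for $S$, and it is invariant under conjugation of $(\phi,\ts)$ by $\du{G}^{\hat J}$ (\cite{kald}).

The function $\Tr(\phi,\ts)$ is also independent of $(H_1,\xi_1)$. Indeed, on the fibre product of two $z$-extensions the two embeddings differ by a central cocycle. This cocycle multiplies $S\Theta_{\phi_H}$ and $\Delta_{III}$ by the same character.

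Let $\kappa$ be a central element of the Lie algebra of $\du{G}$ fixed by the Galois group and by $\theta$. It defines an unramified character $\omega_\kappa$ of the part of $\tilde G(\R,\delta)$ over $\langle\theta\rangle$. It also defines one of $H(\R)$, and the two agree on an element and its norms. Hence
\begin{equation}\label{twist}
\Tr(\phi\,|\cdot|^\kappa,\ts)=\omega_\kappa\Tr(\phi,\ts).
\end{equation}

Suppose that $\phi(\C^\times)$ lies over $\du{T}$ and that $\phi(j)$ normalizes $\du{T}$. For $\nu\in2X_*(\du{T})$ we define the shifted parameter $\phi^\nu$ by
$$\phi^\nu(\zeta)=\zeta^\nu\bar\zeta^{\mathrm{Ad}(\phi(j))\nu}\phi(\zeta),\qquad\phi^\nu(j)=\phi(j).$$

We shall use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item For a quasisplit group, the characters $S\Theta_\phi$ form a basis of the stable virtual characters. Each is induced from any Levi subgroup through which $\phi$ factors (\cite{she79}, \cite[Chapter 18]{abv}).

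\item A stable virtual character with regular infinitesimal character lies in a unique coherent family (\cite[Section 7.2]{green}), all of whose members are stable. If $\re\lambda$ is dominant and $\nu$ is strictly dominant, then the family through $S\Theta_{\phi^\nu}$ at $\lambda+\nu$ takes the value $S\Theta_\phi$ at $\lambda$. These are the stable Hecht--Schmid identities of \cite{she82}. In this generality they follow from \cite[Theorem 1.24, Propositions 8.8 and 16.6]{abv}.

\item If $\Theta$ has infinitesimal character $\lambda_H+\nu$, with $\nu\in X^*(T_H)=X^*(T)^\theta$, then $\Tr(\Theta)$ is an eigenfunction with infinitesimal character $\lambda+\nu$ (\cite{wal}).

\item Suppose that $\phi$ is tempered, the endoscopic datum is elliptic, and $\phi_H$ is discrete. Then $\Tr(\phi,\ts)$ is a twisted character formed from tempered representations (\cite[Sections 3.2--3.3]{wal}, see also \cite{mezo2}).

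\item If $\phi$ is tempered and $s\in\bS_\phi$ is semisimple, then
$$\Tr(\phi,s)=e(\delta)\sum_{\tau\in X_\phi(\delta)}\tau(s)\,\Theta_{\pi_\tau^{\mathrm{ABV}}} .$$
For $\delta=\delta_q$, the representation $\pi_\tau^{\mathrm{ABV}}$ is generic exactly when $\tau=1$. This is (\ref{ameq}) combined with \cite{she08} and \cite[Proposition 5.10]{kal}, in the normalization of \cite{kald,ak}.
\end{enumerate}

\begin{prop}\label{descent}
Suppose that $M$ contains $(\phi,\ts)$. If $\delta$ is not equivalent to an element of $M\delta_q$, then $\Tr(\phi,\ts)=0$. If $\delta\in M\delta_q$, then
$$\Tr^G(\phi,\ts)=\Ind_P^G\,\Tr^M(\phi,\ts).$$
\end{prop}
\begin{proof}
The endoscopic group for $M$ is a Levi subgroup $M_H$ of $H$, and $(H_1,\xi_1)$ restricts to it. Apply (F1) and the stable form of (\ref{indchar}) to $H_1$. We find that $|D(x)|^{1/2}\Tr^G(\phi,\ts)(x)$ is the sum of
$$\Delta^G(\gamma_1,x)\,|D^{M_H}(\gamma)|^{1/2}\,S\Theta^{M_H}_{\phi_H}(\gamma_1)$$
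over the stable classes $\gamma$ in $M_H(\R)$ which are norms of $x$ for $G$.

Given such a $\gamma$, take the torus $S$ in $M$. Then $(\delta,x)$ is conjugate to a pair in $S\delta_q\times S\theta$, which proves the first assertion. Now let $\delta\in M\delta_q$. Lemma \ref{levi} gives an element $m\in M\theta$ which is $G(\R,\delta)$-conjugate to $x$ and has norm $\gamma$ for $M$. A second such element $m'$ is $M$-conjugate to $m$. Since the centralizer of $m$ in $G$ lies in $M$, any element of $G(\R,\delta)$ carrying $m$ to $m'$ lies in $M$. So $m$ is unique up to $M(\R,\delta)$-conjugacy. By (\ref{indchar}), it remains to prove that $\Delta^G(\gamma_1,m)=\Delta^M(\gamma_1,m)$.

Use a $\theta$-stable Borel subgroup between $S$ and $P$. The Galois group preserves the set of roots in the unipotent radical of $P$. The restricted roots outside $M$ are therefore asymmetric, and we take trivial $\chi$-data for them. They then contribute nothing to $\Delta_{II}$.

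The splitting invariant is built from the positive roots which complex conjugation makes negative, and from the Tits representative of an element of the Weyl group of $M$. It is thus the image of the invariant for $M$, and the terms $\Delta_I$ agree. For the same reason, and because the $\chi$-data outside $M$ are trivial, $\xi_S$ and $\xi_H$ are the embeddings constructed in $M$ and $M_H$. So the terms $\Delta_{III}$ agree. Finally, $\varepsilon$ depends only on minimal Levi subgroups.
\end{proof}

The argument for the next corollary is familiar from \cite[Chapter 4]{arthur}.

\begin{cor}\label{component}
The function $\Tr(\phi,\ts)$ depends only on the image of $\ts$ in $\tilde\cS_\phi$.
\end{cor}
\begin{proof}
Let $\ts$ and $\ts'$ be semisimple elements of the same component. Each normalizes a Borel pair of $\bS_\phi^0$ (\cite[Theorem 7.5]{st}). After conjugating $\ts'$ by $\bS_\phi^0$, we may assume that the pairs coincide. Then $\ts'=y\ts$ with $y$ in their common torus. After conjugating by this torus, we may further assume that $y$ lies in the identity component $Y$ of the centralizer of $\ts$ in it.

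The centralizer of $Y$ gives a Levi subgroup $M$ containing $\phi$, $\ts$ and $\ts'$. By Proposition \ref{descent} we may replace $G$ by $M$, so that $y$ is central. The endoscopic groups for $\ts$ and $\ts'$ then coincide, as do $\varepsilon$, $\Delta_I$ and $\Delta_{II}$. The terms $\Delta_{III}$ differ by the Tate--Nakayama pairing of $z$ with $y$. This is trivial because $Y$ is connected.
\end{proof}

\section{L-packets in Adams-Barbasch-Vogan}\label{abvsec}

Let $\phi$ be arbitrary. Conjugate it so that $\kappa=\frac12\re(\lambda+\mu)$ is dominant, and let $M_\phi$ be the corresponding Levi subgroup. It contains $(\phi,\tilde\bS_\phi)$, so the groups $\bS_\phi$ and $\tilde\bS_\phi$ are the same for $M_\phi$ and $G$. The parameter $\phi$ is essentially tempered for $M_\phi$.

Each $\tau$ therefore gives an essentially tempered representation $\pi_\tau^{M_\phi}$ of a strong real form of $M_\phi$, for which the two parameterizations agree. By definition, $\pi_\tau^{\mathrm{KLS}}$ is the Langlands quotient of $\Ind_P^G\pi_\tau^{M_\phi}$.

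\begin{prop}\label{connected}
The identity in (F5) holds for all $\phi$ if $\pi^{\mathrm{ABV}}_\tau$ is replaced by $I(\phi,\tau)$. Moreover $I(\phi,\tau)\cong\Ind_P^G\pi_\tau^{M_\phi}$ as representations of strong real forms.
\end{prop}
\begin{proof}
Put $\phi_t=\phi\,|\cdot|^{(t-1)\kappa}$ for $t\in\C$. It is tempered when $t$ is imaginary. For all but finitely many $t$, the centralizer $L$ of $\phi_t(\C^\times)$ is that of $\phi(\C^\times)$. For these $t$ we also have $\bS_{\phi_t}=\bS_\phi$.

The construction of $I(\phi_t,\tau)$ in \cite[Chapters 12--13]{abv} is reviewed in \cite[Section 3]{am}. It chooses a maximal torus of $L$ which is maximally split for the involution $\mathrm{Int}(\phi(j))$. It also chooses positive imaginary roots, and positive real roots making the infinitesimal character dominant. The element $\kappa$ is central in $L$ and is fixed by $\phi(j)$, so it vanishes on the real roots. The same choices therefore serve for all $t$ under consideration.

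It follows that $\delta(\tau)$ and the Cartan subgroup of $G(\R,\delta(\tau))$ do not vary with $t$. The character of that Cartan subgroup is multiplied by an unramified character depending holomorphically on $t$. Thus the character of $I(\phi_t,\tau)$ at a regular element is the restriction of an entire function of $t$. The same is true of $\Tr(\phi_t,s)$, by Proposition \ref{descent} and (\ref{twist}). The identity holds for all but finitely many imaginary $t$ by (F5), and so it holds at $t=1$.

On the other hand, apply Proposition \ref{descent}, and then (F5) for $M_\phi$. The Kottwitz sign does not change on passing to a Levi subgroup, so we obtain the same identity with $\Ind_P^G\pi_\tau^{M_\phi}$ in place of $I(\phi,\tau)$. By Fourier inversion on $\cS_\phi$, these two standard modules belong to the same strong real form and have the same character. They are therefore isomorphic.
\end{proof}

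Taking Langlands quotients proves Corollary \ref{cor1}.

\section{L-packets of fundamental series}\label{fundsec}

We call a representation of $\cG_\phi(\delta)$ a \emph{model} for $\phi$ if its character satisfies (\ref{identity}). In this section we construct a model when $\phi$ is fundamental.

Conjugate $\phi$ so that $\lambda$ is strictly dominant. Then $\phi(j)$ normalizes $\du{T}$ and sends positive roots to negative roots, and $\tilde\bS_\phi\subset\du{T}^{\hat J}\rtimes A$. We identify $\du{T}$ with the dual of $S_0$ by means of $B_0$.

Write $\ph(\zeta)=\zeta/|\zeta|$, and let $2\rho$ be the sum of the positive roots of $G$, viewed as a cocharacter of $\du{T}$. Let $\du{\iota}$ be the principal homomorphism of $\du{G}$. Define $\xi_0:{}^LS_0\to{}^LG$ to be the identity on $\du{T}$, with
$$\xi_0(\zeta)=\ph(\zeta)^{2\rho}\times\zeta,\qquad\xi_0(j)=\du{\iota}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\times j .$$
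This L-embedding commutes with $A$. We have $\phi=\xi_0\circ\phi_S$ for a parameter $\phi_S$ of $S_0$. The group $\tilde\bS_\phi$ is the corresponding centralizer for $\phi_S$, and the character of $S_0(\R)$ attached to $\phi_S$ has differential $\lambda-\rho$.

Let $C\in\fB(\delta)$, and choose $g\in G$ with $g^{-1}(C,S_C)g=(B_0,S_0)$. Then $g^{-1}\delta g\in S_0\delta_q$. If $x\in\tilde G(\R,\delta)$ normalizes $C$, then $g^{-1}xg$ lies in $S_0\rtimes A$ and centralizes $g^{-1}\delta g$. We may thus use (\ref{pairing}) to put
$$\langle x,\ts\rangle_C=\langle g^{-1}xg,\ts\rangle .$$
This does not depend on $g$. By Lemma \ref{mult},
$$\Lambda_C(x,\ts^{-1})=\eta(\theta)\,\langle x,\ts\rangle_C^{-1}$$
is a character of the stabilizer of $C$ in $\cG_\phi(\delta)$. Its differential is $\lambda_C-\rho_C$. The invariance properties of (\ref{pairing}) show that conjugation by $\cG_\phi(\delta)$ permutes the pairs $(C,\Lambda_C)$.

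\begin{lem}\label{key}
If $x\in\tilde K$ is strongly regular and lies over $\theta$, then
$$\Tr(\phi,\ts)(x)=(-1)^{q(G^\theta)}\sum_{\substack{C\in\fB(\delta)\\ xCx^{-1}=C}}\frac{\langle x,\ts\rangle_C^{-1}}{\det(1-x^{-1}|\,\fn_C)} .$$
\end{lem}
\begin{proof}
The parameter $\phi_H$ is fundamental. Fix a Borel subgroup of $H$ which is opposite to its complex conjugate, and let $T_H$ be its real maximal torus. The element $\phi(j)$ makes the positive roots of both $\du{G}$ and $\du{H}$ negative. Hence the admissible isomorphism $T_H\cong S_0/(1-\theta)S_0$ given by the two Borel subgroups is defined over $\R$.

On every positive restricted root, and every positive root of $H$, we take
$$a_\alpha=-i,\qquad\chi_\alpha=\ph .$$
Since complex conjugation makes positive roots negative, this extends uniquely to $a$-data and $\chi$-data. Each Galois orbit contains exactly one positive root. The formula of \cite[Section 2.5]{ls} gives $\xi_H(\zeta)=\ph(\zeta)^{2\rho_H}\times\zeta$ and $\xi_S(\zeta)=\ph(\zeta)^{2\rho}\times\zeta$. For the second equality we use that $\du{G}$ and $(\du{G})^\theta$ have the same sum of positive coroots.

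\emph{The stable character.} The parameter $\phi_H$ factors through $\xi_H$. Let $\chi_1$ be the resulting character of $T_{H_1}(\R)$. Its differential is $\lambda_H-\rho_H$. Since $\xi_H$ lifts to the simply connected cover of the derived group of $\du{H}_1$, the restriction of $\chi_1$ to the centre is the central character of the packet of $\phi_H$ (\cite[Section 10.1]{borel}).

Complex conjugation acts on the simple roots by the negative of a permutation. The real points of the adjoint torus are therefore connected, and $\chi_1$ is determined by its differential and its restriction to the centre. Every member of the packet of $\phi_H$ is consequently of the form $\mathcal R(C_H,\chi_1)$. Conversely, the parameter of any $\mathcal R(C_H,\chi_1)$ is essentially tempered with infinitesimal character $\lambda_H$. It is therefore fundamental, it yields the same character $\chi_1$, and so it is equivalent to $\phi_H$.

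The norms of $x$ are compact, and we choose compact lifts. By Lemma \ref{charform}, the sum in (\ref{transdef}) becomes a sum over the \emph{points} $\gamma\in T_H(\R)$ which are norms of $x$. The point $\gamma$ contributes
\begin{equation}\label{term}
\frac{(-1)^{q(H)}\,\Delta(\gamma_1,x)\,\chi_1(\gamma_1)}{|D(x)|^{1/2}\,\ph\prod_{\beta>0}(1-\beta(\gamma)^{-1})} .
\end{equation}

\emph{The indexing sets.} Each Borel subgroup $C$ normalized by $x$ gives a conjugate $(\delta',t\theta)$ of $(\delta,x)$ with $t\in S_0$, and hence a point $\gamma\in T_H$. These subgroups $C$ form a torsor under the $\theta$-fixed Weyl group. By strong regularity, they correspond bijectively to the points of the Weyl group orbit of $\gamma$.

The element $\delta'\delta_q^{-1}$ normalizes $S_0$, and its image in the Weyl group carries the complex conjugate of $\gamma$ to $\gamma$. So $\gamma$ is real exactly when $\delta'\in S_0\delta_q$, which is to say when $C\in\fB(\delta)$. It remains to evaluate (\ref{term}) for the point attached to such a $C$.

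\emph{The term $\Delta_I$.} By Lemma \ref{tits}, the splitting invariant of $S_0$ is represented by
$$h\Big(\prod_{\alpha>0}\alpha^\vee(-i)\Big)n(w_0)\,\bar h^{-1}=h\;\iota\left(\begin{smallmatrix}0&-i\\-i&0\end{smallmatrix}\right)h=1 .$$
Hence $\Delta_I=1$.

\emph{The term $\Delta_{II}$.} The determinant $\det(1-x^{-1}|\,\fn_C)$ is a product over the positive restricted roots. The factors are $1-N\alpha(t)^{-1}$ in types $R_1$ and $R_2$, and $1+N\alpha(t)^{-1}$ in type $R_3$. All the numbers $N\alpha(t)$ and $\beta(\gamma)$ have absolute value one. For such a number $u$,
$$\ph\Big(\frac{u-1}{-i}\Big)=\frac{-i}{\ph(1-u^{-1})},\qquad\ph(u+1)=\frac1{\ph(1+u^{-1})} .$$
The indivisible restricted roots are the roots of $G^\theta$. Writing $p(\cdot)$ for the number of positive roots, we obtain
$$\Delta_{II}=(-i)^{p(G^\theta)-p(H)}\,\frac{\ph\prod_{\beta>0}(1-\beta(\gamma)^{-1})}{\ph\det(1-x^{-1}|\,\fn_C)} .$$
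We also have $|D(x)|^{1/2}=|\det(1-x^{-1}|\,\fn_C)|$.

\emph{The term $\Delta_{III}$.} On $W_\R$, both $\xi_S$ and $\xi_0$ lift to $(\du{G}_{\mathrm{sc}})^\theta\rtimes W_\R$, and the lifts agree on $\C^\times$. They thus differ by a Galois cocycle in the torus $(\du{T}_{\mathrm{sc}})^\theta$. Complex conjugation acts on a basis of the cocharacters of this torus by the negative of a permutation, so the cocycle is a coboundary. We may therefore replace $\xi_S$ by $\xi_0$.

Now take $u=\phi(w)$ in the definition of $\Delta_{III}$. Then $b=\phi_S$, and $b_1$ is the parameter of $\chi_1$. Functoriality of the pairing gives
$$\Delta_{III}=\langle x,\ts\rangle_C\;\chi_1(\gamma_1).$$

\emph{The constant.} We have shown that (\ref{term}) equals the term for $C$ in the asserted sum, multiplied by
\begin{equation}\label{const}
(-1)^{q(H)}\;i^{\,d(T^\theta)-d(T_H^{\min})}\,(-i)^{p(G^\theta)-p(H)} .
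\end{equation}
Computing $\dim\fp$ for $H$ from a minimal Levi subgroup and from a fundamental torus gives
$$2q(H)=p(H)+d(T_H)-d(T_H^{\min}).$$
In the same way, $2q(G^\theta)=p(G^\theta)+d(S_0^\theta)-d(T^\theta)$. The tori $T_H$ and $S_0^\theta$ are isogenous, so (\ref{const}) equals $(-1)^{q(G^\theta)}$.
\end{proof}

\begin{prop}\label{fund}
If $\phi$ is fundamental, then $V=\bigoplus_C\mathcal R(C,\Lambda_C)$ is a model for $\phi$. Here $C$ runs over representatives of the $\cG_\phi(\delta)$-orbits on $\fB(\delta)$.
\end{prop}
\begin{proof}
We have $e(\delta)(-1)^{q(\delta)}\eta(\theta)=(-1)^{q(G^\theta)}$ by Lemma \ref{sign}. Lemmas \ref{charform} and \ref{key} therefore give (\ref{identity}) on the strongly regular elements of $\tilde K$. By Lemma \ref{unique}, it suffices to show that $\Tr(\phi,\ts)$ is a twisted character formed from fundamental series with infinitesimal character $\lambda$.

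By (\ref{twist}) we may assume that $\phi$ is tempered. Let $Y$ be a maximal torus of the centralizer of $\ts$ in $\bS_\phi$, and let $M$ be the Levi subgroup given by the centralizer of $Y$. For $M$, the endoscopic datum is elliptic and $\phi_H$ is discrete. By (F4) and Proposition \ref{descent}, $\Tr(\phi,\ts)$ is a twisted character formed from tempered representations. By (F3) these have infinitesimal character $\lambda$, and so they are fundamental series.
\end{proof}

\section{The comparison of L-packets}\label{compsec}

\subsection{Induction and translation}\label{translation}

\begin{lem}\label{induce}
Suppose that $M$ contains $(\phi,\tilde\bS_\phi)$. If $\delta\in M\delta_q$, then a model for $M$ induces to a model for $G$. If $\delta$ is not equivalent to an element of $M\delta_q$, then zero is a model. Consequently every regular $\phi$ has a model.
\end{lem}
\begin{proof}
Let $\delta\in M\delta_q$. By Lemma \ref{levi}, the group $\cG_\phi(\delta)$ is the product of $G(\R,\delta)$ and the corresponding fibre product for $M$. The first two assertions then follow from (\ref{indchar}) and Proposition \ref{descent}.

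Let $\phi$ be regular. The element $\re(\lambda+\mu)+r\im(\lambda+\mu)$ is centralized by $\phi$ and $\tilde\bS_\phi$. For generic real $r$ it has the same centralizer as $\lambda+\mu$. The parameter $\phi$ is fundamental for the resulting Levi subgroup, and Proposition \ref{fund} applies.
\end{proof}

To translate a singular parameter we need a Weyl chamber which is preserved by elements of every component of $\tilde\bS_\phi$.

\begin{lem}\label{chamber}
After conjugating $\phi$, we may assume the following.
\begin{enumerate}[label=(\alph*)]
\item The group $\phi(\C^\times)$ lies over $\du{T}$, the element $\phi(j)$ normalizes $\du{T}$, and $\re\lambda$ is dominant.
\item The group $E=\tilde\bS_\phi\cap(\du{T}^{\hat J}\rtimes A)$ surjects onto $\tilde\cS_\phi$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L$ be the centralizer of $\lambda$ and $\mu$ in $\du{G}$. It is connected, and $\phi(j)$ acts on it as an involution. The image of $\bS_\phi^0$ is the identity component of the fixed-point group. Hence $\bS_\phi^0$ has a unique open orbit on the flag variety of $L$, and $\tilde\bS_\phi$ preserves this orbit.

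Choose a Borel subgroup $B_L$ in the open orbit. It contains a $\phi(j)$-stable maximal torus $T_L$, which is unique up to conjugation by a unipotent subgroup of $B_L$ fixed by $\phi(j)$ (\cite{spr}). Every component of $\tilde\bS_\phi$ therefore contains an element normalizing $(B_L,T_L)$.

Order the roots of $T_L$ in $\du{G}$ lexicographically by their values on $\re\lambda$, $\im\lambda$, $\re\mu$ and $\im\mu$, and use $B_L$ when all four vanish. The elements just found preserve this positive system. Conjugate the resulting Borel pair to $(\du{B},\du{T})$.
\end{proof}

Let $F$ be an algebraic representation of $G\rtimes\langle\theta\rangle$. Its character on $T\theta$ is
$$f_F=\sum_{\nu'\in X^*(T)^\theta}m_{\nu'}e^{\nu'},$$
where $m_{\nu'}$ is the trace of $\theta$ on the weight space of $\nu'$. This function is invariant under the $\theta$-fixed Weyl group, which contains the Weyl group of $H$. It is thus a linear combination of characters of algebraic representations of $H$. Moreover $\tr F(x)=f_F(\gamma)$ whenever $\gamma$ is a norm of $x$. If $\Theta(\cdot)$ is a stable coherent family on $H_1(\R)$, we conclude that
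\begin{equation}\label{tensor}
\tr F\cdot\Tr\Theta(\lambda_H+\nu)=\sum_{\nu'}m_{\nu'}\Tr\Theta(\lambda_H+\nu+\nu'),\qquad\nu\in X^*(T)^\theta .
\end{equation}

\begin{prop}\label{model}
Every $\phi$ has a model.
\end{prop}
\begin{proof}
Arrange $\phi$ as in Lemma \ref{chamber}, and put $\nu=4\rho$. The parameter $\phi^\nu$ is regular. The elements of $E$ are semisimple and fix $\nu$, so they centralize $\phi^\nu$. Each $\ts\in E$ defines the same endoscopic datum for $\phi$ and $\phi^\nu$.

Let $V'$ be a model for $\phi^\nu$, regarded as a representation of $\tilde G(\R,\delta)\times_A\pi_0(E)$. Let $F$ be the irreducible representation of $G$ with lowest weight $-\nu$, extended to $\tilde G$ so that $A$ fixes the lowest weight vectors. Let $V$ be the summand of $V'\otimes F$ with generalized infinitesimal character $\lambda$.

Fix $\ts\in E$, and let $\Theta(\cdot)$ be the coherent family through $S\Theta_{\phi^\nu_H}$. By (\ref{tensor}) and (F3), the function $e(\delta)\Theta_V(\cdot,\ts^{-1})$ is the sum of those terms $m_{\nu'}\Tr\Theta(\lambda_H+\nu+\nu')$ for which $\lambda+\nu+\nu'=w\lambda$ with $w$ in the Weyl group of $G$. For such a weight $\nu'$ of $F$,
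$$|\nu|\ge|\nu'|=|w\re\lambda-(\re\lambda+\nu)|\ge|\nu| .$$
Since $\re\lambda+\nu$ is strictly dominant, equality forces $w\re\lambda=\re\lambda$. Thus $\nu'=-\nu$. By (F2),
$$e(\delta)\,\Theta_V(\cdot,\ts^{-1})=\Tr\Theta(\lambda_H)=\Tr(\phi,\ts),\qquad\ts\in E .$$

The kernel of $\pi_0(E)\to\tilde\cS_\phi$ is a finite abelian group which commutes with $G(\R,\delta)$ on $V$. By Corollary \ref{component}, $\Theta_V(\cdot,v)=\Theta_V(\cdot,1)$ for every $v$ in this kernel. Its nontrivial isotypic subspaces therefore have character zero, and so they vanish. Hence $V$ is a representation of $\cG_\phi(\delta)$. A second application of Corollary \ref{component} gives (\ref{identity}) for all semisimple $\ts$.
\end{proof}

\subsection{The proof of Theorem \ref{main} (a)}

Suppose first that $\phi$ is essentially tempered, and let $V$ be a model. By Proposition \ref{connected}, the $\tau^{-1}$-isotypic subspace of $V$ for $\cS_\phi$ has the character of $I(\phi,\tau)$ if $\tau\in X_\phi(\delta)$, and has character zero otherwise. The modules $I(\phi,\tau)$ are irreducible. So $V$ restricts to $V_\phi(\delta)$.

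For general $\phi$, apply this to the Levi subgroup $M_\phi$ of Section \ref{abvsec} and induce. The result is a model by Lemma \ref{induce}, and it restricts to $V_\phi(\delta)$ by Proposition \ref{connected}.

It remains to prove uniqueness. The group $\cG_\phi(\delta)$ permutes the summands $I(\phi,\tau)\boxtimes\tau^{-1}$. An extension is therefore determined by the actions of the stabilizers $\cG_\tau$ on these summands, and its character determines the characters of these actions. A standard module has only scalar endomorphisms. Two actions of $\cG_\tau$ thus differ by a character of $\cG_\tau/(G(\R,\delta)\times\cS_\phi)$. The Langlands quotient occurs once in $I(\phi,\tau)$, so the character of $I(\phi,\tau)\boxtimes\tau^{-1}$ does not vanish identically on any coset. Hence the two actions are equal. \qed

\subsection{The proof of Theorem \ref{main} (b)}

Here $\delta=\delta_q$. For a representation $V$ of $G(\R,\delta_q)$, let $\Wh(V)$ be the dual of the space of continuous Whittaker functionals on its smooth globalization. The functor $\Wh$ is exact, and the Jacquet integral gives an isomorphism $\Wh(\Ind_P^GV)\cong\Wh(V)$ (\cite{chm}, \cite[Chapter 15]{wallach}). This isomorphism commutes with $A_M$, because the integral is formed with a Tits representative which $A_M$ fixes.

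By exactness there is a linear form $\wh$ on the twisted characters over $\theta$ such that $\wh(\Theta_V)=\tr(\theta\,|\Wh(V))$. It satisfies
\begin{equation}\label{whprop}
\wh(\Ind_P^G\Theta)=\wh(\Theta),\qquad\wh(\tr F\cdot\Theta)=\tr(\theta\,|\,F)\,\wh(\Theta).
\end{equation}
To see the second equation, filter $F$ by the heights of its weights. This gives a $\theta$-equivariant surjection from $\Wh(V)\otimes F$ onto the associated graded space of $\Wh(V\otimes F)$. The two dimensions are additive in $V$, and they agree for principal series. They therefore agree for all subquotients of principal series, and hence for all $V$.

By (F5) and Proposition \ref{connected}, the space $\Wh(V_\phi(\delta_q))=\Wh(I(\phi,1))$ is a line. The element $(\theta,\ts^{-1})$ acts on it by the root of unity
$$c(\phi,\theta)=\wh(\Tr(\phi,\ts)).$$
This scalar is the same for all $\ts$ over $\theta^{-1}$, since $\cS_\phi$ acts trivially on $I(\phi,1)$. We must show that $c(\phi,\theta)=1$.

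\begin{lem}\label{constant}
Suppose that $\phi$ satisfies Lemma \ref{chamber} (a), that $\re\lambda$ is strictly dominant, and that $\ts\in E$. Let $\Theta(\cdot)$ be the coherent family through $S\Theta_{\phi_H}$. Then the function
$$u(\nu)=\wh(\Tr\Theta(\lambda_H+\nu))$$
is constant on $X^*(T)^\theta$.
\end{lem}
\begin{proof}
By (F1), each member of the family is a linear combination of stable standard characters. Their parameters factor through $\xi_1$, by our convention on the kernel of $H_1(\R)\to H(\R)$. Their transfers are twisted characters by part (a) of the theorem, so $u$ is defined.

The group algebra of $X^*(T)^\theta$ acts on functions by translation. By (\ref{tensor}) and (\ref{whprop}), $u$ is annihilated by $f_F-f_F(1)$ for every $F$. A triangularity argument with highest weights shows that the $f_F$ span the invariants of the $\theta$-fixed Weyl group. The ideal generated by the $f_F-f_F(1)$ thus vanishes only at the identity of $T/(1-\theta)T$. It therefore contains a power of the augmentation ideal, and $u$ is a polynomial function.

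If $\nu\in2X^*(T)^\theta$ is strictly dominant, then $\Theta(\lambda_H+\nu)=S\Theta_{\phi_H^\nu}$ by (F2). In that case $u(\nu)=c(\phi^\nu,\theta)$ has absolute value one. A polynomial which is bounded on these points is constant.
\end{proof}

We now argue by induction on $\dim G$. If a proper Levi subgroup contains a conjugate of $(\phi,\ts)$, then $c(\phi,\theta)=1$ by Proposition \ref{descent}, (\ref{whprop}) and induction.

Lemmas \ref{chamber} and \ref{constant}, together with (F2), give $c(\phi,\theta)=c(\phi^{4\rho},\theta)$. So we may assume that $\phi$ is regular. By the preceding paragraph we may also assume that $\phi$ is fundamental, and that the connected centralizer of $\ts$ in $\bS_\phi$ is central. Then $\phi_H$ is discrete. We normalize $\phi$ as in Section \ref{fundsec} and distinguish two cases.

\medskip
\emph{Case 1: $H$ is not a torus.} Let $\beta$ be a simple root of $H$. It is imaginary on the elliptic torus, and so it is integral for $\lambda_H$. On that torus, the stable character in the proof of Lemma \ref{key} is an alternating sum over the Weyl group of $H$, divided by the Weyl denominator. Hence $\Theta(\lambda_H)+\Theta(s_\beta\lambda_H)$ vanishes on the regular elliptic set.

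The stable discrete series characters are linearly independent on this set, and properly induced characters vanish on it. By (F1),
\begin{equation}\label{hs}
\Theta(\lambda_H)+\Theta(s_\beta\lambda_H)=\sum_km_k\,S\Theta_{\xi_1\circ\phi_k},
\end{equation}
where the $\phi_k$ take values in $\mathcal H$ and none of the $\xi_1\circ\phi_k$ is discrete. Each pair $(\phi_k,\ts)$ is centralized by a noncentral torus, so $c(\phi_k,\theta)=1$ by induction. Applying $\wh\circ\Tr$ to (\ref{hs}) and using Lemma \ref{constant}, we obtain
$$2c(\phi,\theta)=\sum_km_k .$$
Now apply the same lemma to the group $H_1$ itself, with trivial $\theta$ and $\ts$. There $\wh$ is the dimension of the Whittaker space, which is one for every stable standard character. Equation (\ref{hs}) then gives $2=\sum_km_k$. Thus $c(\phi,\theta)=1$.

\medskip
\emph{Case 2: $H$ is a torus.} Let $N(\alpha^\vee)$ be the sum of the $\theta$-orbit of a coroot of $G$. Our assumption on the centralizer of $\ts$ implies that $\phi(j)$ acts by $-1$ on these characters of $\du{T}$. The class of $s$ modulo $(1-\theta)\du{T}$ is fixed by $\phi(j)$, so $N(\alpha^\vee)(s)=\pm1$.

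A restricted root comes from $H$ when this value is $1$ in types $R_1$ and $R_2$, or $-1$ in type $R_3$ (\cite[Section 3.4]{ks12}). Roots of types $R_2$ and $R_3$ occur in pairs with the same $N(\alpha^\vee)$. Since $H$ has no roots, all restricted roots are of type $R_1$ and all the values are $-1$. The $N(\alpha^\vee)$ are then the coroots of $G^\theta$, and no sum of two of them can be a coroot. It follows that $G_{\mathrm{sc}}(\R)$ is a product, possibly empty, of copies of $\mathrm{SL}_2(\R)$ and $\mathrm{SL}_2(\C)$.

Consider the summand $\pi=\mathcal R(B_0,\Lambda_{B_0})$ of the model in Proposition \ref{fund}. Let $v$ be a highest weight vector in its lowest $K$-type. The hypercocycle attached to $(\delta_q,\theta)$ is trivial, so $(\theta,\ts^{-1})$ acts on $v$ by
$$\eta(\theta)\det(\theta\,|\,\fn_0\cap\fp)=1 .$$
The elements $t_r=\iota(\mathrm{diag}(r,r^{-1}))$, $r>0$, commute with $\theta$. It therefore suffices to find a Whittaker functional $\ell$ with $\ell(\pi(t_r)v)\ne0$ for some $r$.

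The vector $v$ generates a direct summand of $\pi$ under $G_{\mathrm{sc}}(\R)$, and this summand is a tensor product over the simple factors. Whittaker functions are real analytic in $r$, so we may treat one factor at a time. Let $k>0$ be the weight of $v$ under $\left(\begin{smallmatrix}\cos t&\sin t\\-\sin t&\cos t\end{smallmatrix}\right)$. We realize $v$ in a principal series as a function of the bottom row $(y_1,y_2)$ of a matrix.

For $\mathrm{SL}_2(\R)$ we have a discrete series representation, and $v=(y_2+iy_1)^{-k}$. For $\mathrm{SL}_2(\C)$ we have a unitary principal series, and
$$v=(y_2-iy_1)^k\,(|y_1|^2+|y_2|^2)^{-k/2-1}.$$
Up to a nonzero factor, the Jacquet integral of $\pi(t_r)v$ is $\int_\R Q(u)e^{-i\xi u}du$, where $\xi$ is a positive multiple of $r^2$. In the first case $Q(u)=(u+i)^{-k}$. In the second case
$$Q(u)=\int_\R\frac{(u-i+it)^k\,dt}{(1+u^2+t^2)^{k/2+1}}=\sum_{0\le l\le k/2}c_l\,(u-i)^{k-2l}(1+u^2)^{l-(k+1)/2},$$
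with $c_0>0$. Here the Jacquet integral is defined by analytic continuation in the exponent of the denominator. The function $Q$ varies continuously in $L^2(\R)$ with that exponent, so the formula holds with the $L^2$ Fourier transform.

In both cases the analytic continuation of $Q$ is unbounded near $u=-i$. If its Fourier transform vanished for all $\xi>0$, then $Q$ would extend holomorphically to the lower half-plane. Hence $\ell(\pi(t_r)v)\neq0$ for some $r$, and $c(\phi,\theta)=1$. \qed

\subsection{The proof of Corollary \ref{cor2}}

The maximal proper submodules of the $I(\phi,\tau)$ are permuted by $\cG_\phi(\delta)$. This group therefore acts on
$$\bar V=\bigoplus_{\tau\in X_\phi(\delta)}\pi_\tau^{\mathrm{ABV}}\boxtimes\tau^{-1}.$$
We define $\tilde\pi_{\tilde\tau}$ by the decomposition
\begin{equation}\label{clifford}
\Ind_{\cG_\phi(\delta)}^{\tilde G(\R,\delta)\times\tilde\cS_{\phi,\delta}}\bar V=\bigoplus_{\tilde\tau}\tilde\pi_{\tilde\tau}\boxtimes\tilde\tau^\vee .
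\end{equation}

The bijection of \cite{abv} depends only on the extended group with its Whittaker datum and on the L-group. It is therefore $A$-equivariant. Hence the stabilizer of $\pi_\tau^{\mathrm{ABV}}$ in $\tilde G(\R,\delta)$ and the stabilizer of $\tau$ in $\tilde\cS_{\phi,\delta}$ have the same image in $A$. Call these stabilizers $\tilde G_\tau$ and $\tilde\cS_\tau$. Their fibre product is $\cG_\tau$, and it acts on the summand $\bar V_\tau=\pi_\tau^{\mathrm{ABV}}\boxtimes\tau^{-1}$.

If $U$ is a $\tau$-isotypic representation of $\tilde\cS_\tau$, then $\cS_\phi$ acts trivially on $\bar V_\tau\otimes U$. This tensor product is thus a representation of $\tilde G_\tau$. The functor $U\mapsto\bar V_\tau\otimes U$ is an equivalence onto the $\pi_\tau^{\mathrm{ABV}}$-isotypic representations of $\tilde G_\tau$, with inverse $\mathrm{Hom}_{G(\R,\delta)}(\bar V_\tau,\cdot)$.

If $\tilde\tau$ is induced from $U$, then (\ref{clifford}) shows that $\tilde\pi_{\tilde\tau}$ is induced from $\bar V_\tau\otimes U$. By equivariance, two characters in $X_\phi(\delta)$ are conjugate under $\tilde\cS_{\phi,\delta}$ exactly when their representations are conjugate under $\tilde G(\R,\delta)$. Clifford theory on both sides now shows that $\tilde\tau\mapsto\tilde\pi_{\tilde\tau}$ is a bijection.

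When $\phi$ is tempered, $\bar V=V_\phi(\delta)$. The elements $(c,1)$ with $c\in\tilde G(\R,\delta)/G(\R,\delta)$ represent the cosets of $\cG_\phi(\delta)$ in (\ref{clifford}). Taking the character of (\ref{clifford}) at $(x,\ts^{-1})$ and applying (\ref{identity}) gives (\ref{kalid}). The last assertion of the corollary is Theorem \ref{main} (b), applied with $\tau=1$ and $U$ trivial. \qed

\begin{thebibliography}{CHM}

\bibitem[ABV]{abv} J. Adams, D. Barbasch and D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progress in Mathematics 104, Birkh\"auser, 1992.

\bibitem[AK]{ak} J. Adams and T. Kaletha, \emph{Discrete series L-packets for real reductive groups}, arXiv:2409.13375.

\bibitem[AM]{am} N. Arancibia Robert and P. Mezo, \emph{L-packets over strong real forms}, arXiv:2208.03303.

\bibitem[Art]{arthur} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.

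\bibitem[Bor]{borel} A. Borel, \emph{Automorphic L-functions}, Proc. Sympos. Pure Math. 33, part 2 (1979), 27--61.

\bibitem[Bou]{bou} A. Bouaziz, \emph{Sur les caract\`eres des groupes de Lie r\'eductifs non connexes}, J. Funct. Anal. 70 (1987), 1--79.

\bibitem[CHM]{chm} W. Casselman, H. Hecht and D. Mili\v{c}i\'c, \emph{Bruhat filtrations and Whittaker vectors for real groups}, Proc. Sympos. Pure Math. 68 (2000), 151--190.

\bibitem[FZ]{fz} S. Fomin and A. Zelevinsky, \emph{Totally nonnegative and oscillatory elements in semisimple groups}, Proc. Amer. Math. Soc. 128 (2000), 3749--3759.

\bibitem[Ka1]{kal} T. Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. 184 (2016), 559--632.

\bibitem[Ka2]{kald} T. Kaletha, \emph{On the local Langlands conjectures for disconnected groups}, arXiv:2210.02519.

\bibitem[KM]{km} T. Kaletha and P. Mezo, \emph{On the refined local Langlands conjecture for discrete L-parameters of inner forms of quasi-split disconnected real reductive groups}, with an appendix by D. Davis, arXiv:2605.06922.

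\bibitem[KV]{kv} A. Knapp and D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton University Press, 1995.

\bibitem[KS1]{ks} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

\bibitem[KS2]{ks12} R. Kottwitz and D. Shelstad, \emph{On splitting invariants and sign conventions in endoscopic transfer}, arXiv:1201.5658.

\bibitem[LS]{ls} R. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987), 219--271.

\bibitem[Me1]{mezo1} P. Mezo, \emph{Character identities in the twisted endoscopy of real reductive groups}, Mem. Amer. Math. Soc. 222 (2013).

\bibitem[Me2]{mezo2} P. Mezo, \emph{Tempered spectral transfer in the twisted endoscopy of real groups}, J. Inst. Math. Jussieu 15 (2016), 569--612.

\bibitem[Mok]{mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

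\bibitem[Sh1]{she79} D. Shelstad, \emph{Characters and inner forms of a quasi-split group over $\R$}, Compositio Math. 39 (1979), 11--45.

\bibitem[Sh2]{she82} D. Shelstad, \emph{L-indistinguishability for real groups}, Math. Ann. 259 (1982), 385--430.

\bibitem[Sh3]{she08} D. Shelstad, \emph{Tempered endoscopy for real groups III}, Represent. Theory 12 (2008), 369--402.

\bibitem[Sh4]{she12} D. Shelstad, \emph{On geometric transfer in real twisted endoscopy}, Ann. of Math. 176 (2012), 1919--1985.

\bibitem[Spr]{spr} T. Springer, \emph{Some results on algebraic groups with involutions}, Adv. Stud. Pure Math. 6 (1985), 525--543.

\bibitem[Ste]{st} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[Vog]{green} D. Vogan, \emph{Representations of real reductive Lie groups}, Progress in Mathematics 15, Birkh\"auser, 1981.

\bibitem[Wad]{wal} J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue IV: transfert spectral archim\'edien}, arXiv:1403.1454. Chapter IV of C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progress in Mathematics 316, Birkh\"auser, 2016.

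\bibitem[Wal]{wallach} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\end{thebibliography}

\end{document}
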